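\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}

\title{Zeta functions of random graphs near the critical circle}
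\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C80, 60B20; Secondary 11M41, 30C85, 37C30}
\keywords{Random graph, Ihara zeta function, non-backtracking matrix, logarithmic capacity, resampling}

\begin{document}
\begin{abstract}
We study the poles of the Ihara zeta function of a sparse random graph, that is, the reciprocals of its non-backtracking eigenvalues. For the Erd\H{o}s--R\'enyi graph with constant mean degree $\alpha>1$, Bordenave, Lelarge and Massouli\'e showed that the second eigenvalue has modulus at most $\sqrt\alpha+o(1)$ and conjectured the matching lower bound. We prove two results. The first says that eigenvalues accumulate at every point of the circle of radius $\sqrt\alpha$, which settles the conjecture. The second says that, under a general resampling assumption, the spectrum cannot be confined to a set of logarithmic capacity less than $\sqrt\alpha$. We verify this assumption for stochastic block models, directed Erd\H{o}s--R\'enyi graphs and random lifts.
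\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background}

Let $G$ be a finite graph with non-backtracking matrix $B$. Its Ihara zeta function is
\[
\zeta_G(z)=\exp\Bigl(\sum_{k\ge1}\frac{z^k}{k}\tr B^k\Bigr)=\det(I-zB)^{-1}.
\]
If $G$ is $(\alpha+1)$-regular, the Ihara--Bass formula places every non-real eigenvalue of $B$ on the circle $|\lambda|=\sqrt\alpha$, and the Riemann hypothesis for $\zeta_G$ is equivalent to the Ramanujan property; see Terras~\cite{Ter11}. For irregular graphs there is no such reduction to the spectrum of one symmetric matrix.

Order the eigenvalues so that $|\lambda_1|\ge|\lambda_2|\ge\cdots$. For the Erd\H{o}s--R\'enyi graph $G(n,\alpha/n)$ with fixed $\alpha>1$, Bordenave, Lelarge and Massouli\'e~\cite{BLM18} proved that, with high probability,
\[
\lambda_1=\alpha+o(1),\qquad |\lambda_2|\le\sqrt\alpha+o(1).
\]
Their analogous theorem for block models confirmed the prediction of Krzakala et al.~\cite{KMM13} on spectral clustering. They conjectured that
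\begin{equation}\label{eq:conj}
|\lambda_2|\ge\sqrt\alpha-o(1),
\end{equation}
and obtained a weaker bound concerning the singular values of powers of $B$. The cavity computation of Saade, Krzakala and Zdeborov\'a~\cite{SKZ14} also predicts a spectral edge at $\sqrt\alpha$. We are not aware of an earlier proof of \eqref{eq:conj}.

Upper bounds of the same form are due to Bordenave~\cite{Bor20} for random lifts, where $\sqrt\alpha$ is the spectral radius on the universal cover \cite{AFH15}. For directed Erd\H{o}s--R\'enyi graphs, see Coste~\cite{Cos23}. In the directed model, Sah, Sahasrabudhe and Sawhney~\cite{SSS23} showed that the empirical spectral distribution converges, using estimates on small singular values.

In this paper, we obtain lower bounds by adapting an argument of Nakano and Suzuki~\cite{NS26}. Following work of Buzzi~\cite{Buz02}, they proved that zeta functions of random dynamical systems have natural boundaries. Our first result is a counterpart for finite graphs: poles of $\zeta_G$ approach every point of the circle $|z|=\alpha^{-1/2}$. The models and the notation are described in Section~\ref{sec:setting}.

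\begin{thm}\label{thm:circle}
Let $B_n$ be one of the following random matrices:
\begin{itemize}
\item[(a)] the non-backtracking matrix of $G(n,\alpha/n)$, where $\alpha>1$;
\item[(b)] an $n\times n$ matrix with independent Bernoulli$(\alpha/n)$ entries, where $\alpha>1$;
\item[(c)] the non-backtracking matrix of a uniform random $n$-lift of a fixed graph $X$ as in {\rm(M3)} below, where $\alpha$ is the Perron eigenvalue of the non-backtracking matrix of $X$.
\end{itemize}
Then
\begin{equation}\label{eq:circle}
\max_{|w|=\sqrt\alpha}\dist(w,\spec B_n)\longrightarrow0\qquad\text{in probability.}
\end{equation}
In cases {\rm(a)} and {\rm(b)}, $|\lambda_i|\to\sqrt\alpha$ in probability for every fixed $i\ge2$. In particular, \eqref{eq:conj} holds. In case {\rm(c)}, the largest modulus of a new eigenvalue tends to $\sqrt\alpha$ in probability.
\end{thm}

The convergence \eqref{eq:circle} also holds for the block models of \cite{BLM18}. We deduce it from the following result, which requires no upper bound on the spectrum.

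\begin{thm}\label{thm:cap}
Suppose that $(B_n)$ satisfies \hyperref[ass:R]{\rm(R)} from Section~\ref{sec:setting} with rate $\alpha$. If $K\subset\C$ is compact and $\capa K<\sqrt\alpha$, then
\[
\PP(\spec B_n\subset K)\longrightarrow0.
\]
\end{thm}

Let us comment on the proof and on \hyperref[ass:R]{(R)}. The argument of \cite{NS26} runs as follows. Continuation across the circle increases a conformal radius. Hence, on an event of positive probability, the first $k-1$ traces determine the $k$th up to an exponentially small error. One then resamples part of the randomness, stays in that event, and changes the $k$th trace but not the earlier ones. The link between continuation and predictability goes back to Szeg\H{o}~\cite{Sze22}; see also Breuer and Simon~\cite{BS11}.

For a matrix of size at most $n^2$ with spectrum in $K$, the corresponding prediction error is at most $n^2(\capa K+o(1))^k$. Two difficulties arise. The factor $n^2$ forces us to take $k$ equal to a large multiple of $\log n$, beyond the scale at which the graph resembles a tree. Moreover, we must produce a fluctuation of size about $\alpha^{k/2}$, which is much more than the effect of one new cycle. We therefore resample about $n^{1-c}$ edges at once. The traces become polynomials of bounded degree in the resampling variables, and Parseval's identity adds up the squares of about $\alpha^k$ small perturbations. These two features are the content of \hyperref[ass:R]{(R)}. The method gives no information on the density of eigenvalues, and the existence of a limiting spectral distribution in case (a) is not addressed here.

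The remaining sections are arranged as follows. Section~\ref{sec:circle} derives Theorem~\ref{thm:circle} from Theorem~\ref{thm:cap}, which is proved in Section~\ref{sec:cap}. In Section~\ref{sec:example} we check \hyperref[ass:R]{(R)} for the three families of graphs.

\section{Setting and assumptions}\label{sec:setting}

\subsection{Basic notions}

We write \emph{whp} for ``with probability tending to one as $n\to\infty$'', and $[n]=\{1,\dots,n\}$. Undirected graphs are simple. The non-backtracking matrix of a graph is indexed by its directed edges. Its entry at $((u,v),(v',w))$ is $1$ if $v'=v$ and $w\ne u$, and is $0$ otherwise. For $k\ge1$, the trace of its $k$th power counts the closed walks $(v_i)_{i\in\mathbb Z/k\mathbb Z}$ with $v_{i+1}\ne v_{i-1}$ for all $i$. We call these closed non-backtracking walks.

We consider three models.

\begin{itemize}
\item[(M1)] \emph{Block models.} The set $[n]$ is partitioned into $V_1,\dots,V_r$, with $r$ fixed and $|V_a|/n\to\pi_a>0$. Let $W$ be a fixed symmetric, nonnegative, irreducible $r\times r$ matrix. Distinct vertices $u\in V_a$ and $v\in V_b$ are joined with probability $W_{ab}/n$, independently over pairs. We assume that the Perron eigenvalue $\alpha$ of $(W_{ab}\pi_b)$ exceeds $1$, and $B_n$ is the non-backtracking matrix. The case $r=1$ is $G(n,\alpha/n)$.

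\item[(M2)] \emph{Directed graphs.} Each arc $(u,v)\in[n]^2$ is present independently with probability $\alpha/n$, where $\alpha>1$, and $B_n$ is the adjacency matrix.

\item[(M3)] \emph{Random lifts.} Let $X$ be a finite connected graph of minimum degree at least $2$ which is not a cycle. Its non-backtracking matrix $B_X$ is irreducible, with Perron eigenvalue $\alpha>1$. Orient the edges of $X$ and attach to each edge $e=(o,o')$ an independent uniform permutation $\sigma_e$ of $[n]$. The lift has vertex set $V(X)\times[n]$ and edges joining $(o,x)$ to $(o',\sigma_ex)$. Its non-backtracking matrix is $B_n$. The eigenvalues that remain after removing those of $B_X$, with multiplicity, are called new.
\end{itemize}

For a compact set $K\subset\C$, write $\|p\|_K=\max_K|p|$. The logarithmic capacity of $K$ satisfies
\begin{equation}\label{eq:cheb}
\capa K=\lim_{k\to\infty}\min\bigl\{\|p\|_K^{1/k}:p\text{ monic of degree }k\bigr\}.
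\end{equation}
It is unchanged when finitely many points are added to $K$, and it is continuous along decreasing sequences of compact sets. See \cite[Chapter~5]{Ran95} for these facts.

Let $\MM$ be a finite set, and give the cube $\{-1,1\}^\MM$ the uniform probability measure. A function on the cube has an expansion $f=\sum_{T\subset\MM}\hat f(T)\xi^T$, where $\xi^T=\prod_{s\in T}\xi_s$. Its degree is the largest $|T|$ with $\hat f(T)\ne0$. For $s\in\MM$ and $S\subset\MM$, put
\[
D_sf=\tfrac12\bigl(f|_{\xi_s=1}-f|_{\xi_s=-1}\bigr),\qquad
D_S=\prod_{s\in S}D_s,\qquad \Inf_s(f)=\|D_sf\|_2^2 .
\]
Then $D_Sf=\sum_{T\supset S}\hat f(T)\xi^{T\setminus S}$. If $f$ has degree at most $J$, Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_{s\in\MM}\Inf_s(f)\le J\|f\|_2^2,\qquad
\sum_{S\subset\MM}\|D_Sf\|_2^2\le2^J\|f\|_2^2 .
\end{equation}
For real $f$ we also have Bonami's inequality $\|f\|_4^4\le9^J\|f\|_2^4$; see \cite[Chapter~9]{OD14}. A \emph{subcube} of codimension $l$ is obtained by fixing $l$ coordinates, and it carries its own uniform probability measure.

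\subsection{The main assumptions}

Let $(B_n)$ be random square matrices with integer entries, where $B_n$ has size at most $n^2$ for large $n$. A \emph{resampling scheme} for $B_n$ consists of a random environment $\omega$, a finite set $\MM=\MM(\omega)$, and matrices $B(\omega,\xi)$ indexed by $\xi\in\{-1,1\}^\MM$. We require $B(\omega,\xi)$ to have the law of $B_n$ when $\xi$ is uniform given $\omega$. Set
\[
t_k(\xi)=\tr B(\omega,\xi)^k,\qquad k\ge0 .
\]
A set $S\subset\MM$ is \emph{$m$-visible at $\xi$} if $D_St_k(\xi)\ne0$ for some $k\le m$.

\begin{assump}[R]\label{ass:R}
The sequence $(B_n)$ satisfies (R) with rate $\alpha>1$ if, for all $\theta\in(0,1)$ and $A>0$, there are resampling schemes, integers $k_n\ge A\log n$ and a constant $J\ge1$ with the following properties.
\begin{itemize}
\item[(1)] Whp, the functions $t_0,\dots,t_{k_n}$ have degree at most $J$.
\item[(2)] For each fixed $L$, whp the pair $(\omega,\xi)$ is such that, for every $I\subset\MM$ with $|I|\le L$, at least $\alpha^{\theta k_n}$ subsets of $\MM\setminus I$ are $k_n$-visible at $\xi$.
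\end{itemize}
\end{assump}

\begin{assump}[UB]\label{ass:UB}
The sequence $(B_n)$ satisfies (UB) with rate $\alpha$ if there is a finite set $F\subset\C$ such that, for every $\eta>0$, whp all eigenvalues of $B_n$ lie within distance $\eta$ of $\{|\lambda|\le\sqrt\alpha\}\cup F$.
\end{assump}

The first assumption is verified in Section~\ref{sec:example}.

\begin{prop}\label{prop:models}
The models {\rm(M1)}, {\rm(M2)} and {\rm(M3)} satisfy \hyperref[ass:R]{\rm(R)} with rate $\alpha$.
\end{prop}

The second is supplied by the following known results.

\begin{prop}\label{prop:known}
Let $\varepsilon>0$.
\begin{itemize}
\item[(i)] For $G(n,\alpha/n)$ \cite[Theorem~3]{BLM18} and for {\rm(M2)} \cite{Cos23}, whp $|\lambda_1-\alpha|\le\varepsilon$ and $|\lambda_2|\le\sqrt\alpha+\varepsilon$.
\item[(ii)] For {\rm(M3)}, whp all new eigenvalues have modulus at most $\sqrt\alpha+\varepsilon$ \cite{Bor20}.
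\item[(iii)] In {\rm(M1)}, suppose that $(W_{ab}\pi_b)$ is primitive with constant row sums, and that $|V_a|/n=\pi_a+O(n^{-\gamma})$ for some $\gamma>0$. Then \hyperref[ass:UB]{\rm(UB)} holds with $F$ the spectrum of $(W_{ab}\pi_b)$ \cite[Theorem~4]{BLM18}.
\end{itemize}
\end{prop}

\begin{remark}
Growth of neighbourhoods at rate $\alpha$ does not by itself bound $|\lambda_2|$ from below. For an integer $\alpha\ge2$, the de Bruijn digraph on $\alpha^h$ vertices is $\alpha$-regular, and all its eigenvalues other than $\alpha$ vanish.
\end{remark}

\section{Accumulation on the critical circle}\label{sec:circle}

In this section we take Theorem~\ref{thm:cap} and Proposition~\ref{prop:models} for granted.

\begin{prop}\label{prop:accum}
If $(B_n)$ satisfies \hyperref[ass:R]{\rm(R)} and \hyperref[ass:UB]{\rm(UB)} with the same rate $\alpha$, then \eqref{eq:circle} holds.
\end{prop}

\begin{proof}
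Put $R=\sqrt\alpha$. Fix $w$ with $|w|=R$ and $\varepsilon\in(0,R)$, and let
\[
K_0=\{\lambda:|\lambda|\le R,\ |\lambda-w|\ge\varepsilon\}.
\]
The complement of $K_0$ in the Riemann sphere is simply connected. Its image $U$ under $\lambda\mapsto1/\lambda$ is a bounded domain that properly contains $\{|z|<1/R\}$. Let $\phi:\D\to U$ be conformal with $\phi(0)=0$ and $\phi'(0)>0$. The map $z\mapsto\phi^{-1}(z/R)$ sends $\D$ into itself and is not onto, so $\phi'(0)>1/R$ by Schwarz's lemma. By \cite[Theorem~5.2.3]{Ran95},
\[
\capa K_0=1/\phi'(0)<R .
\]

Consequently, for some $\eta\in(0,\varepsilon)$, the closed $\eta$-neighbourhood $K$ of $K_0\cup F$ has capacity less than $R$. By Theorem~\ref{thm:cap}, whp some eigenvalue lies outside $K$. By \hyperref[ass:UB]{(UB)}, whp this eigenvalue is within distance $\eta$ of $\{|\lambda|\le R\}\cup F$. It is then within distance $2\varepsilon$ of $w$. Applying this to a finite $\varepsilon$-net of the circle proves \eqref{eq:circle}.
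\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Propositions~\ref{prop:models}, \ref{prop:known} and \ref{prop:accum} give \eqref{eq:circle} in all three cases, and also for the block models in Proposition~\ref{prop:known}(iii). By \eqref{eq:circle}, for any fixed $i$ and $\varepsilon>0$, whp more than $i$ distinct eigenvalues lie within distance $\varepsilon$ of the circle. The remaining assertions follow from this and Proposition~\ref{prop:known}.
\end{proof}

\section{The capacity bound via resampling}\label{sec:cap}

We turn to Theorem~\ref{thm:cap}. We first show that a polynomial of bounded degree which is small on a set of positive measure is small in $L^2$ on a subcube of bounded codimension. We then bound such norms from below by counting visible sets.

\subsection{Two lemmas on polynomials}

The combination of random restrictions with the invariance principle used here is standard; see \cite{DSTW14,MNV16}.

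\begin{lem}\label{lem:smallball}
For $J\ge1$ and $\delta>0$ there is $\tau\in(0,1)$ with the following property. Let $g$ be a real function of degree at most $J$ on a cube, with $\Var g>0$ and $\Inf_s(g)\le\tau\Var g$ for all $s$. Then
\[
\PP\bigl(|g|\le\tau\sqrt{\Var g}\bigr)<\delta .
\]
\end{lem}

\begin{proof}
Normalize so that $\Var g=1$. Let $\tilde g$ be the same multilinear polynomial evaluated at independent standard Gaussians. By the invariance principle \cite[Theorem~2.1]{MOO10}, the distribution functions of $g$ and $\tilde g$ differ by at most $C_J\tau^{1/(8J)}$. By the Carbery--Wright inequality \cite[Theorem~8]{CW01}, $\PP(|\tilde g|\le u\|\tilde g\|_2)\le C_Ju^{1/J}$ for $u>0$. Since $\|\tilde g\|_2\ge1$,
\[
\PP(|g|\le\tau)\le2C_J\tau^{1/(8J)}+C_J(2\tau)^{1/J},
\]
which is less than $\delta$ for small $\tau$.
\end{proof}

\begin{lem}\label{lem:restrict}
Let $f$ be a real function of degree at most $J$ on a cube, with $\|f\|_2=1$, and let $\gamma>0$. Then the restriction $g$ of $f$ to some subcube of codimension at most $J/\gamma$ satisfies
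\[
\|g\|_2^2\ge\tfrac12,\qquad \Inf_s(g)\le9^J\sqrt{8J\gamma}\quad\text{for all free coordinates }s .
\]
\end{lem}

\begin{proof}
Let $I=\{s:\Inf_s(f)>\gamma\}$, so that $|I|\le J/\gamma$ by \eqref{eq:parseval}. Fix the coordinates in $I$ uniformly at random, and let $g$ be the resulting restriction. We have $\EE\|g\|_2^2=1$, and the inequalities of Jensen and Bonami give $\EE\|g\|_2^4\le\|f\|_4^4\le9^J$. By the Paley--Zygmund inequality, $\|g\|_2^2\ge\frac12$ with probability at least $9^{-J}/4$. In the same way,
\[
\EE\sum_{s\notin I}\Inf_s(g)^2\le\sum_{s\notin I}\|D_sf\|_4^4\le9^J\sum_{s\notin I}\Inf_s(f)^2\le9^JJ\gamma .
\]
So $\sum_{s\notin I}\Inf_s(g)^2$ exceeds $8\cdot81^JJ\gamma$ with probability at most $9^{-J}/8$. Some restriction therefore has both properties.
\end{proof}

\subsection{Resampling inside a subcube}

The next lemma plays the role that martingale convergence plays in \cite{NS26}.

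\begin{lem}\label{lem:increment}
Let $\delta\in(0,1)$ and $l\ge1$, and let $E$ be a subset of a cube with measure at least $\delta$. There is a subcube $Q$ of codimension at most $l2^{l+1}/\delta$ such that $E$ has relative measure at least $\delta/2$ in every subcube obtained from $Q$ by fixing at most $l$ further coordinates.
\end{lem}

\begin{proof}
Start with the whole cube. Suppose that $E$ has relative measure $\delta'\ge\delta$ in the current subcube, and that fixing at most $l$ more coordinates yields relative measure below $\delta/2$. The average over all values of these coordinates is $\delta'$. Hence some other choice of values yields relative measure at least $\delta'+2^{-l-1}\delta$, and we pass to that subcube. This can happen at most $2^{l+1}/\delta$ times.
\end{proof}

\begin{prop}\label{prop:remez}
For $J\ge1$ and $\delta\in(0,1)$ there are constants $L$ and $C_1$ with the following property. For every subset $E$ of a cube with measure at least $\delta$, there is a subcube $Q$ of codimension at most $L$ such that
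\[
\|f\|_{L^2(Q)}\le C_1\max_{E\cap Q}|f|
\]
for all complex functions $f$ of degree at most $J$.
\end{prop}

\begin{proof}
Let $\tau$ be given by Lemma~\ref{lem:smallball} for $J$ and $\delta/2$. Choose $\gamma>0$ with $9^J\sqrt{8J\gamma}\le\tau\delta/24$, and take $Q$ from Lemma~\ref{lem:increment} with $l=\lceil J/\gamma\rceil$. By treating real and imaginary parts separately, we may assume that $f$ is real and that $\|f\|_{L^2(Q)}=1$. We must bound $M=\max_{E\cap Q}|f|$ from below, so assume that $M\le1/4$.

Apply Lemma~\ref{lem:restrict} on $Q$ to obtain $g$, and put $v=\Var g$. By the choice of $Q$,
\begin{equation}\label{eq:small}
\PP(|g|\le M)\ge\delta/2 .
\end{equation}
Chebyshev's inequality gives $\PP(|g-\EE g|>2\sqrt{v/\delta})\le\delta/4$. Therefore $|\EE g|\le M+2\sqrt{v/\delta}$, and
\[
\tfrac12\le(\EE g)^2+v\le2M^2+9v/\delta .
\]
It follows that $v\ge\delta/24$, so all influences of $g$ are at most $\tau v$. Lemma~\ref{lem:smallball} and \eqref{eq:small} now imply $M>\tau\sqrt v\ge\tau\sqrt{\delta/24}$.
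\end{proof}

\subsection{The lower bound from mixed differences}

Fix an environment $\omega$ of a resampling scheme. For each $k\ge0$, let $p_k$ be a monic polynomial of degree $k$, and set
\[
f_k(\xi)=\tr p_k\bigl(B(\omega,\xi)\bigr).
\]
Thus $f_k$ is $t_k$ plus a fixed linear combination of $t_0,\dots,t_{k-1}$.

\begin{lem}\label{lem:lower}
Suppose that $t_0,\dots,t_m$ have degree at most $J$. Let $Q$ be a subcube with set of fixed coordinates $I$, and let $V(\xi)$ be the number of subsets of $\MM\setminus I$ that are $m$-visible at $\xi$. Then the mean of $V$ over $Q$ is at most
\[
8^J\sum_{k=0}^m\|f_k\|_{L^2(Q)}^2 .
\]
\end{lem}

\begin{proof}
Let $S$ be $m$-visible at $\xi$, and let $k$ be the least index with $D_St_k(\xi)\ne0$. Then $|S|\le J$ and $D_Sf_k(\xi)=D_St_k(\xi)$. Traces are integers, so this number is a nonzero multiple of $2^{-|S|}$. Hence
\[
4^{-J}V(\xi)\le\sum_{k=0}^m\sum_{S\subset\MM\setminus I}|D_Sf_k(\xi)|^2 .
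\]
Average over $Q$, and apply \eqref{eq:parseval} to the restrictions of the $f_k$ to $Q$.
\end{proof}

\subsection{Proof of the capacity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Choose $\kappa>1$ with $\capa K<\kappa<\sqrt\alpha$. By \eqref{eq:cheb}, there are a constant $C_0$ and monic polynomials $p_k$ of degree $k$ with $\|p_k\|_K\le C_0\kappa^k$ for all $k\ge0$. Choose $\theta\in(0,1)$ and $A>0$ such that
\begin{equation}\label{eq:choice}
A\log(\alpha^\theta/\kappa^2)>5,
\end{equation}
and take the schemes, $k_n$ and $J$ from \hyperref[ass:R]{(R)}.

Suppose that, for some $\delta>0$, we have $\PP(\spec B_n\subset K)\ge2\delta$ for infinitely many $n$. Let $L$ and $C_1$ be given by Proposition~\ref{prop:remez}. For these $n$, the set
\[
E_\omega=\{\xi:\spec B(\omega,\xi)\subset K\}
\]
has measure at least $\delta$ with probability at least $\delta$. Whp, $\omega$ satisfies item (1) of \hyperref[ass:R]{(R)}. By Markov's inequality, whp the set of $\xi$ for which item (2) fails with this $L$ has measure at most $2^{-L-1}$. For large $n$ we can thus fix an environment $\omega$ with all three properties.

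Let $Q$ be the subcube associated with $E_\omega$ by Proposition~\ref{prop:remez}. On $E_\omega$ we have $|f_k|\le n^2\|p_k\|_K$, and so
\[
\|f_k\|_{L^2(Q)}\le C_0C_1n^2\kappa^{k_n},\qquad 0\le k\le k_n .
\]
Since $Q$ has measure at least $2^{-L}$, item (2) holds on at least half of $Q$. Lemma~\ref{lem:lower} gives
\[
\tfrac12\alpha^{\theta k_n}\le8^JC_0^2C_1^2\,(k_n+1)\,n^4\kappa^{2k_n}.
\]
However, \eqref{eq:choice} and $k_n\ge A\log n$ imply that $(\alpha^\theta/\kappa^2)^{k_n}\ge(k_n+1)n^5$ for large $n$. The two inequalities are incompatible for large $n$.
\end{proof}

\section{Sparse random graphs}\label{sec:example}

This section contains the proof of Proposition~\ref{prop:models}. Fix $\theta\in(0,1)$ and $A>0$. In each model we choose a small $c\in(0,1)$ and a large integer $j$, and we mark certain objects independently with probability
\[
q=n^{-1-c}.
\]
Implied constants may depend on the model, on $c$ and on $j$, but not on $n$.

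\subsection{Two counting lemmas}

\begin{lem}\label{lem:sparse}
Let $\Lambda\ge1$ and $A'>0$. Consider a random graph on at most $\Lambda n$ vertices in which each pair of vertices is, independently, a plain edge, a marked edge or a non-edge. Suppose that each vertex has expected plain degree at most $\Lambda$, and that each pair is marked with probability at most $\Lambda n^{-1-c}$. Then there is $J=J(\Lambda,A',c)$ such that whp no connected subgraph with at most $A'\log n$ edges contains more than $J$ marked edges.
\end{lem}

\begin{proof}
The expected number of cycles formed by marked edges is at most $\sum_{i\ge3}(\Lambda^2n^{-c})^i=o(1)$. So whp the marked edges form a forest. In that case, every connected subgraph has a spanning tree containing all its marked edges, and it suffices to consider trees.

A tree with $i$ edges is the image of a rooted plane tree whose edges are labelled plain or marked. There are at most $8^i$ such labelled shapes. In the expected number of embeddings of a shape, the root contributes a factor at most $\Lambda n$, each plain edge at most $\Lambda$, and each marked edge at most $\Lambda^2n^{-c}$. The expected number of offending trees is therefore at most
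\[
\Lambda n^{1-cJ}\sum_{i\le A'\log n}(8\Lambda^2)^i,
\]
which tends to zero if $J$ is large.
\end{proof}

\begin{lem}\label{lem:count}
Mark the elements of a finite set independently with probability $q$, and let $\TT$ be a family of $j$-element subsets. Suppose that, for some $N=N(n)$,
\begin{itemize}
\item[(i)] $|\TT|\asymp N^j$;
\item[(ii)] for $1\le i\le j$, each member of $\TT$ shares exactly $i$ elements with $O(N^{j-i})$ members.
\end{itemize}
If $\mu=Nq\to\infty$, then there is $\eta>0$ such that whp at least $\eta\mu^j$ members of $\TT$ are fully marked, and no element lies in more than $\mu^{j-1/4}$ of these.
\end{lem}

\begin{proof}
Let $Z$ be the number of fully marked members, and let $Y$ be the number of ordered pairs of intersecting fully marked members. Then $\EE Z\asymp\mu^j$ and
\[
\Var Z\le\EE Y=O\Bigl(\sum_{i=1}^jN^{2j-i}q^{2j-i}\Bigr)=O(\mu^{2j-1}).
\]
Chebyshev's inequality gives the first assertion. If an element lies in $z$ fully marked members, then $Y\ge z^2$. The second assertion follows from Markov's inequality.
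\end{proof}

\subsection{Graphs with independent edges}

In (M1), fix types $a,b$, possibly equal, with $W_{ab}>0$. In (M2), put $V_a=V_b=[n]$ and let $\dist(v,u)$ be the length of a shortest directed path from $v$ to $u$.

\begin{lem}\label{lem:distance}
In {\rm(M1)} and {\rm(M2)}, for every $\varepsilon>0$ there is $\eta>0$ such that whp at least $\eta n^2$ pairs $(v,u)\in V_b\times V_a$ satisfy $\dist(v,u)\le(1+\varepsilon)\log_\alpha n$.
\end{lem}

\begin{proof}
For (M1) we use \cite[Theorems~3.1, 3.14 and 9.10]{BJR07}. The proportion of vertices of each type that lie in the largest component converges in probability to a positive limit. Moreover, the number of pairs that are connected but at distance greater than $(1+\varepsilon)\log_\alpha n$, divided by $n^2$, tends to zero in probability. This proves the claim. For $G(n,\alpha/n)$, the same results show that the proportion of pairs within this distance tends to $\rho^2$ in probability. Here $\rho>0$ is the survival probability of a Poisson$(\alpha)$ branching process.

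For (M2), let $H_n$ be the number of pairs in question. Breadth-first search shows that the sizes of the successive spheres around a vertex have the same law as in $G(n,\alpha/n)$. Hence $\EE H_n/n^2\to\rho^2$.

Fix $R$. Let $N^+$ be the number of vertices that reach at least $R$ vertices, and let $N^-$ be the number that are reached from at least $R$ vertices. Then $H_n\le N^+N^-+2Rn$. Explorations from two given vertices, stopped once $R$ vertices are found, converge in law to independent stopped Poisson$(\alpha)$ branching processes. By Chebyshev's inequality, $N^\pm/n\to\rho_R$ in probability, where $\rho_R$ is the probability that the total progeny is at least $R$. Since $\rho_R\downarrow\rho$, the positive part of $H_n/n^2-\rho^2$ tends to zero in $L^1$. Together with the limit of the mean, this gives $H_n/n^2\to\rho^2$ in probability.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:models} for {\rm(M1)} and {\rm(M2)}]
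Choose $c$ with $\theta(1+c)<1-c$, and choose $j\ge2$ with $j>A\log\alpha$. Put
\[
\ell=\lfloor(1+c)\log_\alpha n\rfloor,\qquad k_n=j(\ell+1).
\]
A \emph{candidate} is a possible edge $uv$, or arc from $u$ to $v$, with $u\in V_a$, $v\in V_b$ and $u\ne v$. All candidates have the same probability $p\asymp1/n$ in the model. Let $G_0$ be distributed as the model, except that on candidates $p$ is replaced by the solution $p_0$ of
\[
(1-p_0)(1-q/2)=1-p .
\]
Independently, let $\MM$ contain each candidate with probability $q$. With $\omega=(G_0,\MM)$, the graph $G_0\cup\{e\in\MM:\xi_e=1\}$ has the law of the model. This defines the scheme.

Call a closed walk admissible if it is non-backtracking in (M1), or directed in (M2). For $k\ge1$,
\begin{equation}\label{eq:walks}
t_k(\xi)=\sum_\Gamma\ \prod_{e\in E(\Gamma)\setminus G_0}\frac{1+\xi_e}{2},
\end{equation}
where $\Gamma$ runs over the admissible closed walks of length $k$ in $G_0\cup\MM$, and $E(\Gamma)$ is the set of edges of $\Gamma$. Also, $t_0$ has degree at most $1$. Apply Lemma~\ref{lem:sparse} to the underlying simple graph of $G_0\cup\MM$, calling a pair marked if it carries an element of $\MM$. A pair carries at most two such elements, so item (1) of \hyperref[ass:R]{(R)} follows.

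We turn to item (2). Since $p_0/p\to1$, for any fixed $\gamma>0$ and large $n$ the graph $G_0$ stochastically dominates the model with all probabilities multiplied by $1-\gamma$. That model has rate $(1-\gamma)\alpha$. Taking $\gamma$ and $\varepsilon$ small in Lemma~\ref{lem:distance}, we find $\eta>0$ such that whp
\[
H=\{(v,u)\in V_b\times V_a:\dist_{G_0}(v,u)\le\ell\}
\]
has at least $\eta n^2$ elements. Whp $G_0$ also has $O(n)$ edges. Condition on such a $G_0$.

Consider the tuples $(u_1,v_1,\dots,u_j,v_j)$ with $(v_h,u_{h+1})\in H$ for all $h$, where indices are taken modulo $j$. There are at least $\eta^jn^{2j}$ of them. Only $O(n^{2j-1})$ have a repeated vertex or have $u_hv_h\in G_0$ for some $h$, and we discard these. Let $\TT$ be the family of sets $\{u_1v_1,\dots,u_jv_j\}$ given by the remaining tuples. Each set comes from at most $2^jj!$ tuples, so Lemma~\ref{lem:count} applies with $N=n^2$ and $\mu=n^{1-c}$. Thus whp, after any $L$ elements of $\MM$ are excluded, the number of members of $\TT$ contained in the rest of $\MM$ is still at least a constant times $n^{(1-c)j}$. For large $n$, this exceeds $\alpha^{\theta k_n}=O(n^{\theta(1+c)j})$.

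It remains to see that each $S\in\TT$ with $S\subset\MM$ is $k_n$-visible at every $\xi$. Join $v_h$ to $u_{h+1}$ by a shortest path in $G_0$. Together with the edges $u_hv_h$, these paths form a closed walk $\Gamma$ of some length $k\le k_n$, with $E(\Gamma)\setminus G_0=S$. This walk is admissible, because shortest paths do not backtrack and the edges of $S$ do not belong to $G_0$. Every term of \eqref{eq:walks} contributes a nonnegative amount to $D_St_k(\xi)$, and $\Gamma$ contributes $2^{-j}$. Hence $D_St_k(\xi)>0$.
\end{proof}

\subsection{Random lifts}

Edges of a lift cannot be added one at a time, so we exchange them in pairs. The contributions to $D_St_k$ then have both signs, and we select sets $S$ for which no cancellation occurs.

Fix an oriented edge $e_0=(o,o')$ of $X$. In a lift $G$, write $x^-=(o,x)$ and $x^+=(o',\sigma_{e_0}x)$ for $x\in[n]$. A \emph{switch} is a pair $\{x,y\}\subset[n]$ with $x\ne y$. Applying it multiplies $\sigma_{e_0}$ on the right by the transposition of $x$ and $y$. This replaces the \emph{straight} edges $x^-x^+$, $y^-y^+$ by the \emph{crossed} edges $x^-y^+$, $y^-x^+$. We call these four edges the edges of the switch.

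For a set $S$ of disjoint switches, let $G^S$ be $G$ together with their crossed edges. A closed walk in $G^S$ is admissible if its projection to $X$ is a closed non-backtracking walk. If a subset of $S$ is applied to $G$, the closed non-backtracking walks of the resulting lift are exactly the admissible walks whose edges are all present.

Let $\ell$ be the largest multiple of the period of $B_X$ with $\alpha^\ell\le n^{1/3}$. By the Perron--Frobenius theorem,
\[
d:=B_X^\ell(e_0,e_0)\asymp\alpha^\ell\asymp n^{1/3},
\]
and in any lift there are $O(d)$ non-backtracking walks of length at most $\ell+1$ from a given vertex.

Call $y\in[n]$ \emph{good} if distinct non-backtracking walks of length at most $\ell+1$ from $y^-$ have distinct endpoints. A \emph{link} is a pair $(y,x)$ such that $y$ is good and some non-backtracking walk of length $\ell+1$ begins with the step $y^-\to y^+$ and ends with the step $x^-\to x^+$. The part of this walk from $y^+$ to $x^-$ has length $\ell-1$ and is called the \emph{interior} of the link. The vertices $y^\pm,x^\pm$ are its \emph{ends}. Two links are \emph{separated} if their sets of ends are at distance at least $\ell$ in $G$.

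\begin{lem}\label{lem:rigid}
Let $j\ge3$, and let $(y_h,x_{h+1})$, $h\in\mathbb Z/j\mathbb Z$, be pairwise separated links in a lift $G$. Put $s_h=\{x_h,y_h\}$ and $S=\{s_1,\dots,s_j\}$. For $S'\subset S$, let $B_{S'}$ be the non-backtracking matrix of the lift obtained by applying the switches in $S'$. Then
\[
\sum_{S'\subset S}(-1)^{|S\setminus S'|}\tr B_{S'}^{\,j\ell}=2j\ell .
\]
\end{lem}

\begin{proof}
The points $x_h,y_h$ are all distinct, so the switches are disjoint. An admissible walk that uses no edge of some $s_h$ contributes zero to the alternating sum. Let $\Gamma$ be an admissible closed walk of length $j\ell$ in $G^S$ that uses an edge of every switch.

Remove from $\Gamma$ all steps along edges of switches. There are at least $j$ such steps. What remains is a collection of non-backtracking segments in $G$, and at least $j$ of them run between two different switches. Consider one of these. If it joins ends of two different links, its length is at least $\ell$ by separation. Otherwise, up to reversal, it runs from $y_h^\pm$ to $x_{h+1}^\pm$ for some $h$, and it avoids the edge $y_h^-y_h^+$. Since $y_h$ is good, such a segment either has length at least $\ell$ or is the interior of the link.

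The total length is $j\ell=j+j(\ell-1)$. So $\Gamma$ has exactly $j$ steps along switches, and all its segments are interiors of links. As $j\ge3$, it visits $s_1,\dots,s_j$ in cyclic order or in the reverse order. At $s_h$ it must use the crossed edge $x_h^-y_h^+$.

Conversely, the $j$ interiors and these $j$ crossed edges form an admissible closed walk. The interiors contain no edge of a switch, by goodness and separation. This walk has $2j\ell$ choices of starting point and direction, and it is present precisely when $S'=S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:models} for {\rm(M3)}]
Choose $0<c<(1-\theta)/3$ and $j\ge3$ with $j>3A\log\alpha$, and put $k_n=j\ell$. Let $G$ be a uniform lift. Independently, let $\MM_0$ contain each switch with probability $q$, and let $\MM$ consist of the members of $\MM_0$ that are disjoint from all other members. Put $\omega=(G,\MM_0)$, and obtain $G_\xi$ from $G$ by applying the switches $s\in\MM$ with $\xi_s=-1$. Given $\MM_0$ and $\xi$, the lift $G_\xi$ is uniform. So this is a resampling scheme, and $G_\xi$ is independent of $\MM_0$.

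The function $t_0$ is constant. For $k\ge1$, $t_k$ is a sum over admissible closed walks in $G^\MM$, and each term depends only on the switches used by the walk. Regard the edges of $G$ as plain, and add a marked edge $x^-y^-$ for each $\{x,y\}\in\MM_0$. A crossed edge $x^-y^+$ can be replaced by the path $x^-y^-y^+$. Thus a closed walk of length $k$ in $G^\MM$ yields a connected subgraph with at most $2k$ edges that contains the marked edge of each switch used. Lemma~\ref{lem:sparse}, applied conditionally on $G$, proves item (1) of \hyperref[ass:R]{(R)}.

For item (2), we take all links in the uniform lift $G_\xi$. Reveal one at a time the $O(d)$ edges that determine whether a given $y$ is good. Each leads to a previously seen vertex with conditional probability $O(d/n)$. So $y$ fails to be good with probability $O(d^2/n)=o(1)$, and whp at least $n/2$ points are good. Condition on such a lift.

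Each good $y$ is the first entry of exactly $d$ links, and each $x$ is the second entry of at most $d$ links. There are thus between $nd/2$ and $nd$ links. A given link fails to be separated from only $O(d^2)=o(nd)$ links. Hence the family $\TT$ of sets $S$ described in Lemma~\ref{lem:rigid} satisfies $|\TT|\asymp(nd)^j$.

To specify a member of $\TT$ that shares exactly $i\ge1$ switches with a given one, first choose these switches, their positions and their orientations. This can be done in $O(1)$ ways. Then go around the cycle, starting from a shared switch. For each remaining $h$ there are at most $d$ choices of $x_h$ given $y_{h-1}$, and at most $n$ choices of $y_h$. So Lemma~\ref{lem:count} applies to $\MM_0$ with $N=nd$ and $\mu\asymp n^{1/3-c}$.

Given that $S\in\TT$ is contained in $\MM_0$, it fails to be contained in $\MM$ with probability at most $2jnq=o(1)$. By Markov's inequality, whp only $o(\mu^j)$ members are lost in this way. Therefore whp, after any $L$ elements of $\MM$ are excluded, the number of members of $\TT$ contained in the rest of $\MM$ is at least a constant times $n^{(1/3-c)j}$. For large $n$, this exceeds $\alpha^{\theta k_n}\le n^{\theta j/3}$.

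Finally, disjoint transpositions commute. Changing the coordinates of $\xi$ in a set $S'\subset\MM$ therefore amounts to applying the switches of $S'$ to $G_\xi$. By Lemma~\ref{lem:rigid}, each $S\in\TT$ with $S\subset\MM$ satisfies
\[
|D_St_{k_n}(\xi)|=2^{-j}\cdot2j\ell\ne0 .
\]
These sets are $k_n$-visible at $\xi$, which proves item (2).
\end{proof}

\end{document}
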